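\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\BN{\mathbb N}\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BC{\mathbb C}
\def\fg{\mathfrak g}\def\cA{\mathcal A}\def\tA{\tilde{\mathcal A}}
\def\cU{\mathcal U}\def\cT{\mathcal T}\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\cC{\mathcal C}\def\cD{\mathcal D}\def\tK{\widetilde{\mathcal K}}
\def\Uh{\mathbf U_h}\def\Xh{\mathbf X_h}
\def\UZ{\mathbf U_{\BZ}}\def\VZ{\mathbf V_{\BZ}}\def\XZ{\mathbf X_{\BZ}}
\def\UL{\mathbf U_\Lambda}\def\VL{\mathbf V_\Lambda}\def\XL{\mathbf X_\Lambda}
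\def\bm{\mathbf m}\def\bn{\mathbf n}\def\bc{\mathbf c}\def\bq{\mathbf q}
\def\bom{{\boldsymbol\omega}}\def\sP{\mathsf P}
\def\ve{\varepsilon}\def\ot{\otimes}\def\ho{\hat\otimes}\def\tri{\triangleright}
\def\Zuh{\widehat{\BZ[u]}}
\def\ev{\mathrm{ev}}
\DeclareMathOperator*{\Av}{Av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Unified quantum invariants for rational homology spheres]{Unified quantum invariants for rational homology spheres in arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a simple complex Lie algebra. Habiro and L\^e proved that the Witten--Reshetikhin--Turaev (WRT) $\fg$ invariants of an integral homology $3$-sphere are the values of a single element of the cyclotomic completion of $\BZ[q]$. We extend this theorem to every \emph{rational} homology $3$-sphere $M$, with an arbitrary colored link inside. The order $b$ of $H_1(M)$ is inverted in the coefficient ring, and the WRT invariant is divided by an explicit root of unity. The order of the quantum parameter need not be prime to $b$. Earlier results of this kind concern $\fg=sl_2$. We deduce that at roots of unity of order prime to $b$ the WRT invariants are algebraic integers and, after normalization, are determined by $b$ and the Le--Murakami--Ohtsuki invariant. We also deduce that the Ohtsuki series has coefficients in $\BZ[1/2b]$. The proof shows that the invariant of $1/a$-surgery is a quasi-polynomial function of the integer $a$, and then substitutes a fraction for $a$.
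\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

Our aim is to attach, to every simple Lie algebra $\fg$ and every rational homology $3$-sphere $M$, one element of a cyclotomic completion from which all the WRT $\fg$ invariants of $M$ are obtained by evaluation. For integral homology spheres this is the main theorem of Habiro and L\^e \cite{HL}. For rational homology spheres it was known, as far as we are aware, only for $\fg=sl_2$, where the principal result is due to Beliakova, B\"uhler and L\^e \cite{BBuL}.

\subsection{The WRT invariant}
Let $\fg$ have rank $\ell$, root lattice $Y$ and weight lattice $X$, and put $D=|X/Y|$. Quantum link invariants are Laurent polynomials in $u=q^{1/2D}$. A root of unity $\zeta$ will be a value of $u$, and $\xi=\zeta^{2D}$ the corresponding value of $q$.

Fix $\Lambda\in\{X,Y\}$. A \emph{$\Lambda$-colored link} is a framed oriented link whose components are labeled by irreducible modules with weights in $\Lambda$. For such a link $L'$ in a closed oriented $3$-manifold $M$, the WRT invariant \cite{Wi,RT,Le2} is a function
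$$\tau^\Lambda_{M,L'}\colon\cZ_\Lambda\to\BC .$$
The choice $\Lambda=X$ gives the $\fg$ invariant, and $\Lambda=Y$ gives the projective invariant $\tau^{P\fg}$. The set $\cZ_\Lambda$ consists of the roots of unity at which neither the Weyl denominator nor the normalizing Gauss sum vanishes. Apart from finitely many roots of small order, these are the sets $\cZ'_\fg$ and $\cZ'_{P\fg}$ of \cite[Section 8.4]{HL}. We omit $L'$ from the notation when it is empty.

There is also an abelian invariant $\gamma^\Lambda_M(\eta)$, a quotient of Gauss sums computed from the linking matrix of a surgery link. We use it only when $\ord(\eta)$ is prime to $|H_1(M)|$, and then it is a root of unity. When $\ord(\eta)$ is a large prime it is a power of a Legendre symbol. Both invariants are defined in Section \ref{sec.WRT}.

\subsection{The rings $\cS_{b,c}$}\label{sec.rings}
Fix an integer $b\ge1$. Each root of unity factors uniquely as
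$$\zeta=\zeta'\omega,$$
where $\ord(\zeta')$ is prime to $b$ and $c=\ord(\omega)$ divides a power of $b$. We call $c$ the \emph{type} of $\zeta$. Set
$$\cS_{b,c}=\varprojlim_f R_f,\qquad R_f=\BZ[1/b][u]/(f),$$
where $f$ runs over the products of cyclotomic polynomials in $u$ all of whose roots have type $c$. With $(q;q)_k=(1-q)\cdots(1-q^k)$, the Chinese remainder theorem gives
$$\varprojlim_k\BZ[1/b][u]/((q;q)_k)=\prod_c\cS_{b,c}.$$
In particular $\cS_{1,1}$ is the Habiro ring $\Zuh$.

For $\zeta$ of type $c$, the substitution $u=\zeta e^{\ve/2D}$ defines the Taylor expansion $T_\zeta\colon\cS_{b,c}\to\BC[[\ve]]$. Its constant term is the evaluation $\ev_\zeta\colon\cS_{b,c}\to\BZ[1/b,\zeta]$. We need two results of Habiro \cite[Theorems 4.1 and 6.1]{Ha1}; see also \cite[Section 3]{BBuL}.
\begin{itemize}
\item[(R1)] Each $T_\zeta$ is injective.
\item[(R2)] Let $p\nmid b$ be a prime. An element of $\cS_{b,c}$ which vanishes at roots of unity of order $cp^j$ for infinitely many $j$ is zero.
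\end{itemize}
Let $\cS^\Lambda_b$ be the product of the $\cS_{b,c}$ over the types $c$ which occur in $\cZ_\Lambda$. When $b$ is odd, every type occurs.

\subsection{Main result and consequences}

\begin{theorem}\label{main}
Let $\fg$ be a simple Lie algebra and $\Lambda\in\{X,Y\}$. Let $M$ be a rational homology $3$-sphere such that $|H_1(M)|$ divides a power of $b$, and let $L'\subset M$ be a $\Lambda$-colored link. There is a unique $J^\Lambda_{M,L'}\in\cS^\Lambda_b$ such that
\begin{equation}\label{eq.main}
\tau^\Lambda_{M,L'}(\zeta)=\gamma^\Lambda_M(\zeta')\,\ev_\zeta\big(J^\Lambda_{M,L'}\big)\qquad\text{for all }\zeta\in\cZ_\Lambda .
\end{equation}
\end{theorem}

The proof is completed in Section \ref{sec.proof}. For $b=1$ and $L'=\emptyset$ one has $\gamma^\Lambda_M=1$, and by uniqueness $J^\Lambda_M$ is the invariant of \cite{HL}. That invariant was first constructed for $sl_2$ by Habiro \cite{Ha3}, and has a second description in type $A$ \cite{BG}.

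For $\fg=sl_2$ and $b>1$, L\^e \cite{Le3} unified the $SO(3)$ invariants at odd orders prime to $b$. Beliakova and L\^e \cite{BL} refined his result, and groups $H_1(M)$ of exponent $2$ are treated in \cite{BBlL}. The paper \cite{BBuL} covers all odd orders and links with odd colors, and B\"uhler \cite{Bu} gave an $SU(2)$ version. In \cite{BBuL} the WRT invariant is divided by invariants of lens spaces, whereas we divide only by a root of unity.

In the following consequences $b=|H_1(M)|$. They are proved in Section \ref{sec.cons}.

\subsubsection{The projective version}
For $\Lambda=Y$ one can return to the variable $q$.

\begin{proposition}\label{p.q}
Either $J^Y_{M,L'}$ or $q^{1/2}J^Y_{M,L'}$ lies in the closure of $\BZ[1/b][q]$ in $\cS^Y_b$.
\end{proposition}

\subsubsection{Integrality of quantum invariants}

\begin{corollary}\label{c.int}
Let $\zeta\in\cZ_\Lambda$, $s=\ord(\zeta)$ and $r=\ord(\xi)$. Then $\tau^\Lambda_{M,L'}(\zeta)\in\BZ[1/\gcd(s,b),\zeta]$. If $\Lambda=Y$, then $\tau^Y_{M,L'}(\zeta)\in\BZ[1/\gcd(r,b),\xi]$. In particular, at roots of unity of order prime to $b$ the WRT invariants are algebraic integers.
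\end{corollary}

For general $\fg$, integrality was known for integral homology spheres \cite{HL}, and for the projective invariant at prime orders \cite{Le2}. For $sl_2$ it holds with no restriction \cite{BCL}. In higher rank our method does not decide integrality at the primes dividing both $b$ and the order.

\subsubsection{Determination of the quantum invariants}

\begin{corollary}\label{c.det}
Fix a type $c$ occurring in $\cZ_\Lambda$ and an odd prime $p\nmid b$. The numbers $\tau^\Lambda_{M,L'}(\zeta)/\gamma^\Lambda_M(\zeta')$, for $\zeta\in\cZ_\Lambda$ of type $c$, are determined by those with $\ord(\zeta)=cp^j$, where $j$ runs over any infinite set. They are also determined by the Taylor expansion of $J^\Lambda_{M,L'}$ at any one root of unity of type $c$.
\end{corollary}

\subsubsection{Integrality of the Ohtsuki series}
Let $\tau^\fg_\infty(M)\in\BQ[[q-1]]$ be the Ohtsuki series \cite{Oh,Le2}.

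\begin{proposition}\label{p.Oh}
The series $\tau^\fg_\infty(M)$ is the Taylor expansion at $u=1$ of both $J^X_M$ and $J^Y_M$. It lies in $\BZ[1/b][[q-1]]$ or in $q^{1/2}\,\BZ[1/b][[q-1]]$, so its coefficients belong to $\BZ[1/2b]$.
\end{proposition}

For $sl_2$ see \cite{Ro,Le3}, and for $b=1$ see \cite{HL}.

\subsubsection{Relation to the Le--Murakami--Ohtsuki invariant}
Habiro and L\^e ask in \cite[Section 1.3]{HL} whether the LMO invariant \cite{LMO} of a rational homology sphere determines its WRT invariants. We answer this at orders prime to $b$. The $SO(3)$ case is in \cite{Le3}.

\begin{corollary}\label{c.LMO}
Suppose $|H_1(M)|=|H_1(M')|=b$, and $M$ and $M'$ have the same LMO invariant. Then for every $\fg$ and $\Lambda$, and every $\zeta\in\cZ_\Lambda$ of order prime to $b$,
$$\tau^\Lambda_M(\zeta)/\gamma^\Lambda_M(\zeta)=\tau^\Lambda_{M'}(\zeta)/\gamma^\Lambda_{M'}(\zeta).$$
If moreover $\ord(\zeta)$ is odd, then $\tau^\Lambda_M(\zeta)=\tau^\Lambda_{M'}(\zeta)$.
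\end{corollary}

\subsection{Outline of the construction}
The proofs in \cite{Le3,BL,BBuL} rest on the explicit cyclotomic expansion of the colored Jones polynomial, and on an identity of Andrews applied to each surgery coefficient. We instead take from \cite{HL} the integrality of $+1$-surgery, and derive the other coefficients from it.

\subsubsection{First step: iterated twists}
Let $L$ be a link with zero linking matrix. Perform $+1$-surgery on $a_i$ parallel copies of its $i$-th component, and color the component itself by a weight $\mu_i$. The integral forms of \cite{HL} give an element $\Psi(a,\mu)\in\Zuh$. The main technical result, Theorem \ref{t.Psi}, says that every Taylor coefficient of $\Psi$ at a root of unity is a quasi-polynomial in $(a,\mu)$, and that the constant term is periodic when the Weyl denominator does not vanish.

\subsubsection{Second step: fractional twists}
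An integer-valued polynomial maps $\BZ[1/b]$ to $\BZ[1/b]$. We may therefore give $a$ and $\mu$ denominators dividing a power of $b$. This accounts for the factor $\zeta'$ of $\zeta$. The factor $\omega$ contributes a finite average whose denominator is invertible. The result is a surgery formula, Proposition \ref{p.chain}, which covers every $M$ after connected sum with lens spaces. Finally we cancel the lens spaces.

\subsubsection{Sources of the method}
The function $\Psi$ is a version, with variable parameters, of the Laplace transform of \cite{BBlL}. The use of the algebra $\cU$ to control central elements comes from \cite[Section 8]{HL}. Lemma \ref{l.radial} is the familiar computation of radial parts of traces, cf.\ \cite{EK}. Congruences between surgery coefficients were exploited by Lackenby \cite{La} and Gilmer \cite{Gi}. From \cite{BBuL} we borrow the splitting of the ring by types, the idea of realizing fractional powers of $q$ inside it, and the idea of placing colored knots in the lens spaces to be canceled.

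\subsection{Organization of the paper}
Section \ref{sec.forms} states the results of \cite{HL} that we use, and extends them to tangles with colored components. Section \ref{sec.twists} studies $\Psi$, and Section \ref{sec.interp} extends it to fractional arguments. The surgery formula is proved in Section \ref{sec.WRT}, and the results above in Section \ref{sec.general}. The appendices contain two elementary lemmas and a list of notation.

\section{Integral forms and colored bottom tangles}\label{sec.forms}

In this section we enlarge the integral forms of \cite{HL} so that they accommodate colored components with arbitrary linking numbers. Statement numbers in \cite{HL} refer to the arXiv version.

\subsection{Notation}
We follow the conventions of \cite[Section 3]{HL}, and $\BN$ contains $0$. Let $W$ be the Weyl group, $t$ the number of positive roots and $\rho$ their half-sum. Short roots have $|\alpha|^2=(\alpha,\alpha)=2$. Thus $Y$ is even, $(X,Y)\subset\BZ$, $(X,X)\subset\frac1D\BZ$ and $2\rho\in Y$. The coset $\rho+\Lambda$ is $W$-stable.

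Put $q=e^h$, $v=q^{1/2}$ and $\cA=\BZ[u^{\pm1}]$. Let $\tA\subset\BC[[\sqrt h]]$ be obtained from $\cA$ by adjoining the square roots of all cyclotomic polynomials in $q$. Since $\cA$ is integrally closed,
\begin{equation}\label{eq.closed}
\tA\cap\BQ(u)=\cA .
\end{equation}
For $\lambda,\mu\in X$ set
$$Q(\lambda)=\tfrac12(|\lambda|^2-|\rho|^2),\qquad A(\lambda,\mu)=\sum_{w\in W}\sgn(w)\,q^{(w\lambda,\mu)},$$
and let
$$\delta=\delta(u)=A(\rho,\rho)=\prod_{\alpha>0}\big(v^{(\alpha,\rho)}-v^{-(\alpha,\rho)}\big).$$
A function $F$ of a weight is \emph{skew} if $F(w\lambda)=\sgn(w)F(\lambda)$ for $w\in W$.

The quantum group $\Uh$ has generators $E_\alpha,F_\alpha,H_\alpha$, with $\Delta(E_\alpha)=E_\alpha\ot1+K_\alpha\ot E_\alpha$. The group-like element $K_\lambda$ acts on weight $\beta$ by $v^{(\lambda,\beta)}$. The adjoint action is written $\tri$. \emph{Even} elements are those in the subalgebra generated by $E_\alpha$, $F_\alpha K_\alpha$ and $K_\alpha^{\pm2}$; this subalgebra is ad-stable. The mirror automorphism $\varphi$ commutes with $\Delta$ and $S$, inverts $v$, fixes each $K_\lambda$, and sends $E_\alpha$ to $-F_\alpha K_\alpha$.

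Let $X_{++}=\rho+X_+$, where $X_+$ is the set of dominant weights. For $\mu\in X_{++}$ let $V(\mu)$ be the irreducible module of highest weight $\mu-\rho$, and let $\tr_\mu(x)=\tr^{V(\mu)}(K_{-2\rho}x)$ be its quantum trace. Then $\tr_\mu(1)=A(\mu,\rho)/\delta$. In each $V(\mu)$ we fix a basis of weight vectors in which Lusztig's integral form $\UZ$ acts by matrices over $\BZ[v^{\pm1}]$. \emph{Matrix coefficients} always refer to these bases.

\subsection{The integral forms of Habiro and L\^e}
For $\bm\in\BN^t$, let $F_\bm$, $K_\bm$, $E_\bm$ and $(q;q)_\bm$ be as in \cite[Sections 3.6, 3.7 and 5.3]{HL}. Up to units, $F_\bm$ and $E_\bm/(q;q)_\bm$ are the PBW monomials in divided powers, and $F_\bm K_\bm$ is even. Let $\beta_\bm$ be the weight of $E_\bm$.

We use the De Concini--Procesi form $\VZ$, the intermediate form $\cU$, the core subalgebra $\Xh$, its integral form $\XZ$ (with scalars extended to our $\tA$), and the twist form $\cT=\cT_+$. The superscript $\ev$ denotes the even part, and $\XZ^{\ev,0}$ is the Cartan part of $\XZ^\ev$.

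\begin{theorem}[Habiro--L\^e]\label{t.HL}
{\rm(a)} $\VZ\subset\cU\subset\UZ$ are Hopf algebras over $\BZ[v^{\pm1}]$, and $\XZ$ is a Hopf algebra over $\tA$ with $\VZ\subset\XZ\subset\tA\,\UZ$. Each is the direct sum of the translates of its even part by $K_\beta$, $\beta\in Y/2Y$. The algebras $\VZ^\ev$, $\cU^\ev$ and $\XZ^\ev$ are spanned respectively by
$$(q;q)_\bm F_\bm K_\bm K_{2\gamma}E_\bn,\qquad F_\bm K_\bm K_{2\gamma}E_\bn,\qquad\sqrt{(q;q)_\bm/(q;q)_\bn}\;F_\bm K_\bm\,y\,E_\bn,$$
with $\gamma\in Y$ and $y\in\XZ^{\ev,0}$.

{\rm(b)} $\VZ^\ev$ and $\XZ^\ev$ are stable under the adjoint action of $\UZ$, and $\varphi$ preserves $\UZ$ and $\VZ^\ev$. The algebra $\XZ^{\ev,0}$ is a Hopf algebra, and for $\lambda\in X$ the character $K_{2\gamma}\mapsto q^{-(\lambda,\gamma)}$ maps it into $\tA$.

{\rm(c)} $\Xh$ is an ad-stable topological Hopf subalgebra of $\Uh\ho\BC[[\sqrt h]]$ containing $\XZ$ and all $\sqrt hH_\alpha$. The functional $\cT\colon\Xh\to\BC[[\sqrt h]]$ is ad-invariant and maps $\XZ^\ev$ into $\tA$. For $y$ in the Cartan part of $\Xh$ and $\gamma\in Y$,
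\begin{equation}\label{eq.T}
\cT(F_\bm K_\bm\,y\,E_\bn)=\delta_{\bm,\bn}\,q^{(\rho,\beta_\bn)}\,\cT(y),\qquad\cT(K_{2\gamma})=q^{-Q(\gamma-\rho)} .
\end{equation}

{\rm(d)} The universal invariant of an $n$-component bottom tangle $T$ with zero linking matrix can be written as $J_T=\sum_{k\ge0}x_k$, with $x_k\in(q;q)_k(\XZ^\ev)^{\ot n}\cap(\cU^\ev)^{\ot n}$.
\end{theorem}

In \cite{HL}, part (a) is contained in Propositions 5.5 and 5.9 and Theorems 5.21 and 8.11. For (b) see Propositions 5.2 and 5.13, Theorems 5.18 and 5.21, and Lemma 5.25. For (c) see Lemma 2.19, Theorem 4.7, and Propositions 4.13 and 5.24. Part (d) is Corollary 8.12 together with Section 8.8.

Functionals on $\Xh$ are tacitly extended to $\Xh[h^{-1}]$. The second formula in \eqref{eq.T} holds for all $\gamma\in X$, because on both sides the coefficient of each power of $\sqrt h$ is a polynomial in $\gamma$.

\subsection{Adjoining the lattice $\Lambda$}
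Define algebras
$$\VL=\sum_{\lambda\in\Lambda}\cA K_{2\lambda}\VZ^\ev,\qquad\cU_\Lambda=\sum_{\lambda\in\Lambda}\cA K_{2\lambda}\,\cU^\ev,\qquad\XL=\sum_{\lambda\in\Lambda}K_{2\lambda}\XZ^\ev,$$
and let $\UL$ be the $\BQ(u)$-span of $\cU_\Lambda$. The \emph{twist operator} is
$$\sP=(\mathrm{id}\,\ho\,\cT)\Delta\colon\Xh\to\Xh .$$
It commutes with the adjoint action, since $\cT$ is ad-invariant and
$$\Delta(z\tri x)=\sum z_{(1)}x_{(1)}S(z_{(3)})\ot(z_{(2)}\tri x_{(2)}).$$

\begin{lemma}\label{l.stable}
{\rm(a)} The functional $\cT$, the quantum traces and the matrix coefficients map $\cU_\Lambda$ into $\cA$ and $\XL$ into $\tA$.

{\rm(b)} Both $\cU_\Lambda$ and $\XL$ are stable under $\sP$.

{\rm(c)} Both are stable under multiplication by $\VL$ and under the adjoint action of $\cU$.
\end{lemma}

\begin{proof}
(a) Elements of $\UZ$ and the $K_{2\lambda}$ act on $V(\mu)$ by matrices over $\cA$. This settles the case of traces and matrix coefficients. The inclusion $\cT(\cU_\Lambda)\subset\cA$ is read off from \eqref{eq.T}.

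For $\XL$ it suffices, by \eqref{eq.T}, to treat $\cT(K_{2\lambda}y)$ with $y\in\XZ^{\ev,0}$. We have $\cT(K_{2\lambda}K_{2\gamma})=q^{-(\lambda,\gamma)}\cT(K_{2\lambda})\cT(K_{2\gamma})$. Hence $\cT(K_{2\lambda}y)=\cT(K_{2\lambda})\cT(y')$, where $y'$ is obtained by applying the character of Theorem \ref{t.HL}(b) to one factor of $\Delta(y)$. Thus $y'\in\XZ^{\ev,0}$ and $\cT(y')\in\tA$.

(b) The coproduct of an even element is a sum of terms $K_\beta x'\ot x''$, with $x',x''$ even and $x''$ of weight $\beta$ \cite[Lemma 3.4]{HL}. Let $\Delta_0$ be the part of $\Delta$ whose second factor has weight $0$. By Theorem \ref{t.HL}(a), and because $K_{2\lambda}$ is group-like, $\Delta_0$ maps $\cU_\Lambda$ into $\cU_\Lambda^{\ot2}$ and $\XL$ into $\XL^{\ot2}$. As $\cT$ vanishes in nonzero weights, $\sP=(\mathrm{id}\ot\cT)\Delta_0$ on these algebras. Now use (a).

(c) The first claim follows from $\VZ^\ev\subset\cU^\ev\cap\XZ^\ev$. For the second, let $\alpha$ be a simple root, $q_\alpha=q^{|\alpha|^2/2}$, and write $q^{(\lambda,\alpha)}=q_\alpha^m$ with $m\in\BZ$. From $E_\alpha\tri x=E_\alpha x-K_\alpha xK_\alpha^{-1}E_\alpha$ we get by induction
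$$E_\alpha^{(n)}\tri K_{2\lambda}=(1-q_\alpha^m)\cdots(1-q_\alpha^{m+n-1})\,E_\alpha^{(n)}K_{2\lambda}.$$
The scalar is divisible by $(q_\alpha;q_\alpha)_n$, so this element lies in $\VL$. Applying $\varphi$ gives $F_\alpha^{(n)}\tri K_{2\lambda}\in\VL$. Now use
$$z\tri(K_{2\lambda}x)=\sum(z_{(1)}\tri K_{2\lambda})(z_{(2)}\tri x).$$
Taking for $z$ the divided powers and $x\in\VZ^\ev$, we see from Theorem \ref{t.HL}(b) that $\UZ\tri\VL\subset\VL$. Taking then $z\in\cU$, and $x$ in $\cU^\ev$ or $\XZ^\ev$, gives the claim.
\end{proof}

Let $\tK_n\subset\Xh^{\ho n}$ be the set of all sums
$$\sum_{k\ge0}x_k,\qquad x_k\in(q;q)_k\XL^{\ot n}\cap\cU_\Lambda^{\ot n}.$$
By \eqref{eq.closed} and (R1), $\tK_0=\Zuh$. An operator from Lemma \ref{l.stable}(b) or (c), applied in one position, preserves $\tK_n$. A functional from Lemma \ref{l.stable}(a), applied in one position, maps $\tK_n$ into $\tK_{n-1}$. Both statements hold term by term.

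\subsection{Universal invariant of a partially colored bottom tangle}
For $sl_2$ and odd colors, the next result corresponds to the appendix of \cite{BBuL}.

\begin{proposition}\label{p.tangle}
Let $T$ be a bottom tangle. Suppose that $n$ of its components form a tangle with zero linking matrix, and that the others are $\Lambda$-colored. Let $x_T$ be obtained from $J_T$ by taking quantum traces in the colored positions. Then $x_T$ is an ad-invariant element of $\tK_n$.
\end{proposition}

\begin{proof}
Ad-invariance follows from that of $J_T$ and of the quantum traces. Call a partially colored bottom tangle \emph{integral} if applying any matrix coefficients to the colored positions of its universal invariant gives an element of $\tK_n$. If the whole linking matrix is zero, the tangle is integral by Theorem \ref{t.HL}(d). We check that three invertible moves preserve integrality. For their effect on universal invariants see \cite[Section 8]{Ha2} and \cite[Section 2]{HL}.

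\emph{Changing the framing of a colored component.} This multiplies all matrix coefficients by a power of $u$.

\emph{Exchanging two adjacent components, one of which has a color $V$, by a crossing of bands at the bottom.} Up to the flip of factors, this is the adjoint action of $\mathcal R^{\pm1}$ on two positions. Each of $\mathcal R^{\pm1}$ is the product of the Cartan factor $\cD^{\pm1}$ and a series of elements of $\cU\ot\cU$ of weights $(-\beta_\bm,\beta_\bm)$; see \cite[Section 3.7 and Theorem 8.11(e)]{HL}. Only finitely many terms act nontrivially on $\operatorname{End}(V)$, and they act there by matrices over $\cA$. On the part of $\operatorname{End}(V)$ of weight $\beta\in Y$, the factor $\cD$ acts as $K_\beta$ in the other position. So the new matrix coefficients are finite $\cA$-linear combinations of old ones, acted on in at most one position by elements of $\cU$. Lemma \ref{l.stable}(c) applies.

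\emph{Adding a full twist between the neighboring legs of two adjacent components, the right one having a color $V$.} This acts by $x\ot y\mapsto(x\ot1)\,\bc^\pm(1\ot y)$, where $\bc^\pm$ are the universal invariants of the two clasps. By \cite[Lemma 3.12 and Proposition 3.10]{HL},
$$\bc^+=\sum_{\bm,\bn}q^{-(\rho,\beta_\bn)}(F_\bm K_\bm\ot F_\bn K_\bn)\,\cD^{-2}\,(E_\bn\ot E_\bm),\qquad\bc^-=(\varphi\ot\varphi)(\bc^+).$$
Move the scalar $(q;q)_\bm$ from $E_\bm$ to $F_\bm K_\bm$. Apart from $\cD^{\mp2}$, each term of $\bc^\pm$ then has its first factors in $\VZ^\ev$ and its second factors in $\UZ$. Finitely many terms survive on $V$, and on the weight $\beta\in\Lambda$ of $V$ the factor $\cD^{\mp2}$ becomes $K_{\mp2\beta}\ot1$. Hence $\bc^\pm$ becomes a matrix with entries in $\VL$, and Lemma \ref{l.stable} applies again.

With the last two moves one can change by $\pm1$ the linking number of a colored component with any other component, leaving the rest of the linking matrix as it is. So the three moves connect $T$ to a tangle with zero linking matrix, and $T$ is integral.
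\end{proof}

\section{Iterated twists}\label{sec.twists}

Here we determine how $\tr_\mu(\sP^ax)$ depends on $a$ and $\mu$, first for generic $q$ and then near a root of unity. We write $\nabla^2$ for the Laplacian of the inner product on $X\ot\BQ$, and call a polynomial \emph{harmonic} if $\nabla^2$ kills it.

\subsection{Reduction to the Cartan part}
Put $Z=K_{4\rho}$. It acts on weight $\beta\in X$ by $q^{(2\rho,\beta)}$, an integral power of $q$.

\begin{lemma}\label{l.radial}
For $x\in\UL$ there are rational functions $R_\nu(z)\in\BQ(u)(z)$, indexed by $\nu\in\rho+\Lambda$ and almost all zero, such that for all large integers $j$ and every ad-invariant functional $f$ on $\Xh$,
$$f(xZ^j)=\sum_\nu R_\nu(q^j)\,f(K_{2\nu+2\rho}Z^j).$$
\end{lemma}

\begin{proof}
From $yy'=\sum y_{(1)}\tri(y'S^2(y_{(2)}))$ we get $f(yy')=f(y'S^2(y))$. Also $f$ vanishes in nonzero weights. So we may assume $x=y^-K_{2\lambda}y^+$, where $\lambda\in\Lambda$, $y^+$ is a word in the $E_\alpha$ of weight $\beta$, and $y^-$ is a word in the $F_\alpha K_\alpha$ of weight $-\beta$. We use induction on the common length of the two words. In length $0$ take $\nu=\lambda-\rho$.

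In positive length, the relation
$$E_\alpha\cdot F_{\alpha'}K_{\alpha'}=v^{-(\alpha,\alpha')}F_{\alpha'}K_{\alpha'}\cdot E_\alpha+\delta_{\alpha,\alpha'}\frac{K_\alpha^2-1}{q_\alpha^{1/2}-q_\alpha^{-1/2}}$$
gives $y^+y^-K_{2\lambda}=Cx+x'$. Here $C\in\BQ(u)$, and $x'$ is a combination of elements of the same form as $x$ with shorter words. Since $S^2(y^+)=q^{-(\rho,\beta)}y^+$,
$$f(y^+y^-K_{2\lambda}Z^j)=q^{-(\rho,\beta)}f(y^-K_{2\lambda}Z^jy^+)=q^{-(\rho,\beta)}q^{j(2\rho,\beta)}f(xZ^j).$$
Therefore $\big(q^{-(\rho,\beta)}q^{j(2\rho,\beta)}-C\big)f(xZ^j)=f(x'Z^j)$. As $(2\rho,\beta)>0$, the first factor is a nonconstant polynomial in $q^j$, and we may divide by it when $j$ is large.
\end{proof}

\subsection{A formula for generic $q$}

\begin{proposition}\label{p.harm}
For $x\in\UL$ there are harmonic polynomials $p_\nu$ with coefficients in $\BQ(u)$, indexed by $\nu\in\rho+\Lambda$ and almost all zero, such that
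$$\tr_\mu(\sP^ax)=\sum_\nu p_\nu(\mu-a\nu)\,q^{(\mu,\nu)-aQ(\nu)}\qquad(a\in\BN,\ \mu\in X_{++}),$$
and $p_{w\nu}(w\lambda)=\sgn(w)p_\nu(\lambda)$ for $w\in W$.
\end{proposition}

\begin{proof}
For $y\in\UL$, formula \eqref{eq.T} shows that $\cT(yZ^j)$ is $q^{-2j^2|\rho|^2}$ times a Laurent polynomial in $q^j$. The trace $\tr_\mu(yZ^j)$ is a Laurent polynomial in $q^j$. Since $Z$ is group-like and $\Delta_0(\UL)\subset\UL^{\ot2}$, there is $\phi_{a,\mu}\in\BQ(u)[z^{\pm1}]$ with
$$\tr_\mu\big(\sP^a(xZ^j)\big)=q^{-2aj^2|\rho|^2}\phi_{a,\mu}(q^j)\qquad\text{for all }j\ge0 .$$
We have to compute $\phi_{a,\mu}(1)$.

Let $\nu_j=\nu+2j\rho$, so that $Q(\nu_j)=Q(\nu)+j(\nu,2\rho)+2j^2|\rho|^2$. For large $j$, \eqref{eq.T} and the Weyl character formula give
$$\tr_\mu\big(\sP^a(K_{2\nu+2\rho}Z^j)\big)=q^{-aQ(\nu_j)}A(\mu,\nu_j)/A(\rho,\nu_j).$$
The denominator is a nonzero Laurent polynomial in $z=q^j$. Let $R'_\nu(z)$ be the quotient by it of the function $R_\nu(z)$ of Lemma \ref{l.radial}. Apply that lemma to $f=\tr_\mu\circ\,\sP^a$, expand $A(\mu,\nu_j)$, and replace $\nu$ by $w\nu$. We obtain
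$$\phi_{a,\mu}(z)=\sum_\nu q^{(\mu,\nu)-aQ(\nu)}\sum_{w\in W}\sgn(w)\,R'_{w\nu}(z)\,z^{(w(\mu-a\nu),2\rho)}$$
for infinitely many values of $z$, hence as rational functions.

Put $z=e^\sigma$, and define polynomials $p_{\nu,m}$ by the Laurent expansion
$$\sum_{w\in W}\sgn(w)\,R'_{w\nu}(e^\sigma)\,e^{\sigma(w\lambda,2\rho)}=\sum_mp_{\nu,m}(\lambda)\,\sigma^m .$$
Comparing constant terms gives the stated formula with $p_\nu=p_{\nu,0}$, and the symmetry under $W$ is visible from the definition.

The definition also gives $\nabla^2p_{\nu,m}=4|\rho|^2p_{\nu,m-2}$. Since $\phi_{0,\mu}$ has no pole at $z=1$, we have $\sum_\nu p_{\nu,-2}(\mu)q^{(\mu,\nu)}=0$ for all $\mu\in X_{++}$. Distinct exponentials are linearly independent over the polynomials, so $p_{\nu,-2}=0$. Hence $p_\nu$ is harmonic.
\end{proof}

\subsection{Behavior at roots of unity}
For a root of unity $\eta$ and $x\in\frac1{2D}\BZ$, let $e_\eta(x)=\eta^{2Dx}$, the value of $q^x$ at $u=\eta$. If $\ord(\eta)$ is prime to $b$, this character extends uniquely to $\frac1{2D}\BZ[1/b]$ with values in the powers of $\eta$.

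\begin{definition}
Let $\Gamma$ be a lattice with a basis, and $\Gamma_+$ a translate of the monoid generated by the basis. A function $F\colon\Gamma_+\to\cS_{b,c}$ is \emph{quasi-polynomial} if, for every $\zeta$ of type $c$, each coefficient of $T_\zeta F$ agrees with a polynomial on each coset of $\ord(\zeta)\Gamma$.
\end{definition}

This includes functions with values in $\Zuh=\cS_{1,1}$, which remain quasi-polynomial in every $\cS_{b,c}$. For $\nu\in X^n$ define a homomorphism $\vartheta_\nu\colon\BZ^n\times X^n\to\frac1{2D}\BZ$ by
$$\vartheta_\nu(a,\mu)=\sum_{i=1}^n\big((\mu_i,\nu_i)-a_iQ(\nu_i)\big).$$

\begin{theorem}\label{t.Psi}
Let $L\subset S^3$ be an $n$-component link with zero linking matrix, and $L'$ a $\Lambda$-colored link disjoint from $L$. There is a function $\Psi\colon\BN^n\times X_{++}^n\to\Zuh$ with the following properties.
\begin{itemize}
\item[(i)] $\Psi(0,\mu)$ is the quantum invariant $J_{L\cup L'}(\mu)$, in which $L_i$ has color $V(\mu_i)$.
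\item[(ii)] $\Psi$ is quasi-polynomial.
\item[(iii)] If $\delta(\zeta)\ne0$, there are $d_\nu\in\BC$, indexed by $\nu\in(\rho+\Lambda)^n$, almost all zero and skew in each $\nu_i$, such that
$$\ev_\zeta\Psi(a,\mu)=\sum_\nu d_\nu\,e_\zeta\big(\vartheta_\nu(a,\mu)\big).$$
\end{itemize}
\end{theorem}

\begin{proof}
Choose a bottom tangle $T$ with closure $L\cup L'$, and write $x_T=\sum x_k$ as in the definition of $\tK_n$. Set
$$\Psi(a,\mu)=(\tr_{\mu_1}\sP^{a_1}\ot\cdots\ot\tr_{\mu_n}\sP^{a_n})(x_T).$$
By Lemma \ref{l.stable} and \eqref{eq.closed}, the contribution of $x_k$ lies in $(q;q)_k\cA$. Thus $\Psi(a,\mu)\in\Zuh$, and (i) holds.

Fix $\zeta$ of order $s$ and an integer $N\ge2$. Choose $k_0$ such that $T_\zeta(q;q)_{k_0}$ is divisible by $\ve^N$. Modulo $\ve^N$, only the $x_k$ with $k<k_0$ contribute to $T_\zeta\Psi$. By Proposition \ref{p.harm} their total contribution to $\Psi$ is a finite sum
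$$\sum_{\nu\in(\rho+\Lambda)^n}p_\nu(\mu-a\nu)\,q^{\vartheta_\nu(a,\mu)},\qquad\mu-a\nu=(\mu_i-a_i\nu_i)_i ,$$
where $p_\nu$ is harmonic, and has the stated $W$-symmetry, in each variable separately. On a coset $\cC$ of $s(\BZ^n\times X^n)$ the function $e_\zeta(\vartheta_\nu)$ has a constant value $e_\zeta(\vartheta_\nu(\cC))$. On $\cC$ the expansion of the sum at $\zeta$ is therefore
\begin{equation}\label{eq.G}
G=\sum_\nu e_\zeta(\vartheta_\nu(\cC))\,(T_\zeta p_\nu)(\mu-a\nu)\,e^{\ve\vartheta_\nu(a,\mu)}=\sum_mG_m(a,\mu)\,\ve^m .
\end{equation}
Here $T_\zeta p_\nu$ is a Laurent series in $\ve$, and each $G_m$ is a polynomial. This proves (ii). The values of the sum lie in $\cA$, so $G_m=0$ for $m<0$.

Now suppose $\delta(\zeta)\neq0$.

\emph{Claim.} $G_0$ does not depend on $\mu$, and $G_1$ has degree at most $1$ in each $\mu_i$.

\emph{Proof of Claim.} Fix $i$, $a$, and the $\mu_j$ with $j\ne i$. Apply to $x_T$ all the operators $\sP^{a_j}$, and all the traces except the $i$-th. The result is an ad-invariant, hence central, element $y=\sum y_k$ of $\tK_1$. It acts on $V(\mu_i)$ by the scalar $\sum_k\pi_k(\mu_i)$, where $\pi_k(\mu_i)\in(q;q)_k\cA$ is the diagonal matrix coefficient of $y_k$ at the highest weight vector. Among the elements $F_\bm K_\bm K_{2\gamma}E_\bn$ spanning $\cU_\Lambda$, only those with $\bm=\bn=0$ contribute to this coefficient. So $\pi_k$ is an $\cA$-linear combination of functions $q^{(\mu_i,\gamma)}$, and
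$$T_\zeta\Psi(a,\mu)\equiv T_\zeta\Big(\delta^{-1}A(\mu_i,\rho)\sum_{k<k_0}\pi_k(\mu_i)\Big)\pmod{\ve^2}.$$
The expression in parentheses is a finite combination of exponentials $q^{(\mu_i,\gamma)}$, $\gamma\in X$, with coefficients regular at $\zeta$. On a coset of $sX$ its constant term is independent of $\mu_i$, and its coefficient of $\ve$ is affine in $\mu_i$. The fixed variables range over a Zariski dense set, so the claim follows.

Because $p_\nu$ is harmonic, direct differentiation shows that each summand of \eqref{eq.G}, and hence $G$, satisfies the heat equation
$$\nabla_{\mu_i}^2G+2\ve\,\frac{\partial G}{\partial a_i}=\ve^2|\rho|^2\,G .$$
The coefficient of $\ve$ reads $\nabla^2_{\mu_i}G_1+2\,\partial G_0/\partial a_i=0$. By the claim $\nabla^2_{\mu_i}G_1=0$. Thus $G_0$ is constant, and equals its value at $(a,\mu)=(0,0)$. This gives (iii), with $d_\nu$ the constant term of $T_\zeta p_\nu(0)$. These numbers do not depend on $\cC$, and they are skew in each $\nu_i$.
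\end{proof}

\section{Fractional arguments}\label{sec.interp}

We now extend a quasi-polynomial function to arguments with denominators dividing a power of $b$. Such an argument $x$ has a residue modulo every integer prime to $b$, but none modulo $c$. The missing residue is supplied by a second argument $y$.

\subsection{Interpolation}

\begin{lemma}\label{l.interp}
Let $F\colon\Gamma_+\to\cS_{b,c}$ be quasi-polynomial, $x\in\Gamma[1/b]$ and $y\in\Gamma$. There is a unique $F[x;y]\in\cS_{b,c}$ with the following property. For $\zeta$ of type $c$ and order $cs'$, the series $T_\zeta F[x;y]$ is obtained by evaluating at $x$ the polynomials which describe $T_\zeta F$ on the coset
$$\{\gamma\in\Gamma\mid\gamma\equiv x\ (\mathrm{mod}\ s'),\ \gamma\equiv y\ (\mathrm{mod}\ c)\}.$$
In each quotient $R_f$, the element $F[x;y]$ is a $\BZ[1/b]$-linear combination of values of $F$.
\end{lemma}

\begin{proof}
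Fix $f$. The ring $R_f$ is free over $\BZ[1/b]$, and the truncated Taylor expansions at the roots of $f$ identify $R_f\ot\BC$ with a product of rings $\BC[\ve]/(\ve^k)$. Choose $N'$ prime to $b$ such that the orders of all roots of $f$ divide $N=cN'$. Choose $\gamma_0\in\Gamma_+$ congruent to $x$ modulo $N'$ and to $y$ modulo $c$.

Identify $\Gamma$ with $\BZ^d$. By hypothesis, $m\mapsto F(\gamma_0+Nm)$ is a polynomial map from $\BN^d$ to $R_f\ot\BC$. Newton's formula writes it as a finite sum
$$\sum_{j\in\BN^d}\binom{m_1}{j_1}\cdots\binom{m_d}{j_d}F_j ,$$
where the iterated differences $F_j\in R_f$ are integral combinations of values of $F$. Substitute $m=(x-\gamma_0)/N\in\BZ[1/b]^d$. The binomial coefficients lie in $\BZ[1/b]$, since they are $p$-adic integers for every prime $p\nmid b$. We get an element of $R_f$ with the prescribed truncated expansions. These expansions determine it, so the elements obtained for different $f$ are compatible and define $F[x;y]$.
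\end{proof}

\subsection{Fractional powers of $q$}
Apply the lemma to $F(m)=u^m$. For $x\in\frac1{2D}\BZ[1/b]$ put $\bq^x=F[2Dx;0]$, and put $\bom=F[0;1]$. For $\zeta=\zeta'\omega$ of type $c$,
$$T_\zeta\bq^x=e_{\zeta'}(x)\,e^{\ve x},\qquad T_\zeta\bom=\omega .$$
Hence $\bq^x\bq^{x'}=\bq^{x+x'}$, and $\bom$ is a root of the $c$-th cyclotomic polynomial. So $\omega\mapsto\bom$ defines a ring homomorphism $\BZ[1/b,\omega]\to\cS_{b,c}$, and we use notation such as $e_\bom(x)$ accordingly. If $c=1$, then $\bom=1$ and $\bq^x$ extends the usual powers of $q$.

\section{Recovering the WRT invariant}\label{sec.WRT}

In this section we define $\tau$ and $\gamma$, and construct the unified invariant of a manifold obtained by rational surgery on an algebraically split link. The symbol $\Av$ denotes the mean value of a periodic function on a coset of a lattice. We drop the superscript $\Lambda$.

\subsection{Gauss sums}
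Let $B=(B_{jk})_{j,k\in I}$ be a nonsingular symmetric integer matrix, with $\sigma_+$ positive and $\sigma_-$ negative eigenvalues. For $\lambda\in X^I$ write $B(\lambda)=\sum_{j,k}B_{jk}(\lambda_j,\lambda_k)$. Choose a characteristic vector $\chi\in\BZ^I$, that is, one with $(B\chi)_j\equiv B_{jj}\pmod2$ for all $j$. For $\eta$ of order prime to $\det B$ put
$$g_B(\eta)=\Av_{\lambda\in\chi\rho+\Lambda^I}e_\eta\big(\tfrac12B(\lambda)\big),\qquad g_\pm(\eta)=\Av_{\lambda\in\rho+\Lambda}e_\eta\big(\pm\tfrac12|\lambda|^2\big).$$
If $B$ is the linking matrix of a surgery link for $M$ and $g_+(\eta)\ne0$, define
$$\gamma_M(\eta)=g_B(\eta)\,g_+(\eta)^{-\sigma_+}g_-(\eta)^{-\sigma_-}.$$
The following standard facts are checked in Appendix \ref{app.Gauss}.

\begin{lemma}\label{l.Gauss}
Let $s=\ord(\eta)$.

{\rm(a)} If $s$ is odd, then $g_+(\eta)\ne0$. If $g_+(\eta)\neq0$, then $g_\pm(\eta)$ are units of $\BZ[1/s,\eta]$.

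{\rm(b)} $\gamma_M(\eta)$ is a root of unity and a topological invariant of $M$. It is multiplicative under connected sum, and equals $1$ for integral homology spheres.

{\rm(c)} If $s$ is odd, then $\gamma_M(\eta)$ depends on $M$ only through $|H_1(M)|$. If $s$ is a prime not dividing $6D$, then $\gamma_M(\eta)=\big(\frac{|H_1(M)|}{s}\big)^\ell$.
\end{lemma}

If $2D\,P(\lambda)$ is a polynomial with integer coefficients on $X^I$, the Chinese remainder theorem gives
\begin{equation}\label{eq.CRT}
\Av e_\zeta(P(\lambda))=\Av e_{\zeta'}(P(\lambda))\cdot\Av e_\omega(P(\lambda)).
\end{equation}
In particular $g_\pm(\zeta)=g_\pm(\zeta')g_\pm(\omega)$. Define
$$\cZ_\Lambda=\{\zeta\mid\delta(\zeta)\ne0,\ g_+(\zeta)\ne0\}.$$

\begin{lemma}\label{l.unique}
A type $c$ occurs in $\cZ_\Lambda$ if and only if $g_+(\omega)\neq0$ for $\omega$ of order $c$. In that case, for every odd prime $p\nmid b$, all roots of unity of order $cp^j$ with $j$ large lie in $\cZ_\Lambda$. Consequently an element of $\cS_{b,c}$ is determined by its values at the elements of $\cZ_\Lambda$ of type $c$.
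\end{lemma}

\begin{proof}
By Galois conjugation, the vanishing of $g_+(\omega)$ depends only on $c$. Now combine \eqref{eq.CRT}, Lemma \ref{l.Gauss}(a), the fact that $\delta$ has finitely many zeros, and (R2).
\end{proof}

\subsection{The WRT invariant of a pair}
Let $\zeta\in\cZ_\Lambda$ have order $s$. Present $(M,L')$ by surgery on a framed link $\hat L=\bigcup_{j\in I}L_j$ with nonsingular linking matrix $B$. Extend the link invariant $J_{\hat L\cup L'}(\lambda)\in\cA$ to all $\lambda\in(\rho+\Lambda)^I$ so that it is skew in each variable. Raising the framing of $L_j$ by one multiplies it by $q^{Q(\lambda_j)}$. Hence Theorem \ref{t.Psi}, applied to one component at a time with the others regarded as colored, shows that its value at $\zeta$ is $s\Lambda$-periodic in each variable. Put
$$\langle\hat L;L'\rangle=\Av_{\lambda\in(\rho+\Lambda)^I}\ev_\zeta\Big(J_{\hat L\cup L'}(\lambda)\prod_{j\in I}\frac{A(\lambda_j,\rho)}\delta\Big),\qquad
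\tau_{M,L'}(\zeta)=\frac{\langle\hat L;L'\rangle}{\langle U_+\rangle^{\sigma_+}\langle U_-\rangle^{\sigma_-}},$$
where $U_\pm$ is the $\pm1$-framed unknot. This is the definition of \cite{Le2} and \cite[Section 8.4]{HL}, with sums over a period replaced by means. See also Remark \ref{r.FR}.

For a periodic skew function $F$ on $\rho+\Lambda$ we have
\begin{equation}\label{eq.unfold}
\Av_\lambda F(\lambda)\,\ev_\zeta A(\lambda,\mu)=|W|\Av_\lambda F(\lambda)\,e_\zeta((\lambda,\mu)),
\end{equation}
and this is again periodic and skew in $\mu$. Using \eqref{eq.unfold}, and completing the square with $\rho+w\rho\in Y$, we find
$$\langle U_\pm\rangle=(\mp1)^t\,\frac{|W|}{\delta(\zeta)}\,e_\zeta\big(\mp\tfrac32|\rho|^2\big)\,g_\pm(\zeta).$$
Consequently
\begin{equation}\label{eq.tau}
\tau_{M,L'}(\zeta)=\frac{(-1)^{t\sigma_+}\,e_\zeta\big(\frac32(\sigma_+-\sigma_-)|\rho|^2\big)}{g_+(\zeta)^{\sigma_+}g_-(\zeta)^{\sigma_-}}\Big(\frac{\delta(\zeta)}{|W|}\Big)^{|I|}\langle\hat L;L'\rangle .
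\end{equation}

\subsection{The surgery formula}
We call $\hat L$ a \emph{chain presentation} if it is obtained from an algebraically split link $L=L_1\cup\dots\cup L_n$ by attaching to each $L_i$ a chain of unknots, possibly empty. Each unknot is a small meridian of its predecessor, with linking number $+1$. The framings are arbitrary integers. Let $i^*\in I$ be the index of the last component of the $i$-th chain, with $i^*=i$ if the chain is empty.

Fix a type $c$ occurring in $\cZ_\Lambda$. By a \emph{unified invariant of type $c$} of $(M,L')$ we mean an element of $\cS_{b,c}$ satisfying \eqref{eq.main} for all $\zeta\in\cZ_\Lambda$ of type $c$. By Lemma \ref{l.unique} there is at most one.

\begin{proposition}\label{p.chain}
Let $\hat L$ be a chain presentation of $(M,L')$, and suppose that $\det B$ divides a power of $b$. Let $\Psi$ be any function with properties {\rm(i)--(iii)} of Theorem \ref{t.Psi}, for $L'$ and the link $L$ with its framings changed to $0$. Put
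$$a_i=(B^{-1})_{ii},\qquad\mu_i=-(B^{-1})_{ii^*}\,\rho,\qquad\kappa=\sum_{i=1}^n\big((B^{-1})_{ii}+(B^{-1})_{i^*i^*}\big).$$
Then the unified invariant of type $c$ exists, and equals
\begin{equation}\label{eq.J}
C\Av_{\lambda\in(\rho+\Lambda)^I}e_\bom\Big(\tfrac12B(\lambda)+\sum_{i=1}^n(\lambda_{i^*},\rho)\Big)\,\Psi\big[(a,\mu);(0,\lambda_1,\dots,\lambda_n)\big],
\end{equation}
where $C$ is the unit
$$C=(-1)^{t\sigma_+}\,q^{(3\sigma_+-3\sigma_--\tr B)|\rho|^2/2}\;\bq^{-\kappa|\rho|^2/2}\;g_+(\bom)^{-\sigma_+}g_-(\bom)^{-\sigma_-}.$$
\end{proposition}

\begin{proof}
The element $C$ is a unit by Lemmas \ref{l.Gauss}(a) and \ref{l.unique}. The function averaged in \eqref{eq.J} has period $c\Lambda^I$, and $c$ is invertible in $\BZ[1/b]$. So \eqref{eq.J} is an element of $\cS_{b,c}$. Let $\zeta=\zeta'\omega\in\cZ_\Lambda$ have type $c$.

A $0$-framed meridian of color $V(\lambda')$ around a component of color $V(\lambda)$ multiplies the link invariant by $A(\lambda,\lambda')/A(\lambda,\rho)$; see the Hopf link formula in \cite[Section 1.2]{Le2}. Let $\lambda_j^+$ be the weight on the successor of $L_j$ in its chain, with $\lambda_{i^*}^+=\rho$. Then
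$$J_{\hat L\cup L'}(\lambda)\prod_{j\in I}\frac{A(\lambda_j,\rho)}\delta=\Psi(0,\lambda_1,\dots,\lambda_n)\prod_{j\in I}q^{B_{jj}Q(\lambda_j)}\frac{A(\lambda_j,\lambda_j^+)}\delta .$$
Evaluate at $\zeta$, insert (iii), and apply \eqref{eq.unfold} along each chain, starting from $L_i$. This gives
\begin{equation}\label{eq.bracket}
\Big(\frac{\delta(\zeta)}{|W|}\Big)^{|I|}\langle\hat L;L'\rangle=e_\zeta\big(-\tfrac12|\rho|^2\tr B\big)\sum_\nu d_\nu\Av_{\lambda\in(\rho+\Lambda)^I}e_\zeta\big(\tfrac12B(\lambda)+(y^\nu,\lambda)\big),
\end{equation}
where $y^\nu\in X^I$ is defined by $(y^\nu,\lambda)=\sum_i\big((\lambda_i,\nu_i)+(\lambda_{i^*},\rho)\big)$.

Split each mean by \eqref{eq.CRT}. In the factor belonging to $\zeta'$ we may complete the square:
$$\tfrac12B(\lambda)+(y^\nu,\lambda)=\tfrac12B(\lambda+B^{-1}y^\nu)-\tfrac12B^{-1}(y^\nu).$$
The $j$-th entry of $B\lambda+y^\nu$ is $B_{jj}\lambda_j$ plus exactly two elements of $\rho+\Lambda$: the weight on the predecessor of $L_j$ (or $\nu_j$, if there is none), and $\lambda_j^+$. Hence $B\lambda+y^\nu\equiv B\chi\rho$ modulo $\Lambda^I$, and
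$$\lambda+B^{-1}y^\nu\in\chi\rho+\Lambda[1/b]^I .$$
Modulo $\ord(\zeta')X^I$ this element is therefore equidistributed over the image of $\chi\rho+\Lambda^I$. Since $B$ is a block sum with one block for each chain,
$$-\tfrac12B^{-1}(y^\nu)=\vartheta_\nu(a,\mu)-\tfrac12\kappa|\rho|^2 .$$
So the factor belonging to $\zeta'$ is $g_B(\zeta')\,e_{\zeta'}\big(\vartheta_\nu(a,\mu)-\frac12\kappa|\rho|^2\big)$.

On the other hand, (iii) and Lemma \ref{l.interp} give
$$\ev_\zeta\Psi\big[(a,\mu);(0,\lambda_1,\dots,\lambda_n)\big]=\sum_\nu d_\nu\,e_{\zeta'}\big(\vartheta_\nu(a,\mu)\big)\,e_\omega\Big(\sum_i(\lambda_i,\nu_i)\Big).$$
Thus the sum over $\nu$ in \eqref{eq.bracket} equals $g_B(\zeta')\,e_{\zeta'}(-\frac12\kappa|\rho|^2)$ times the value at $\zeta$ of the mean in \eqref{eq.J}. Substitute this into \eqref{eq.tau} and use $g_\pm(\zeta)=g_\pm(\zeta')g_\pm(\omega)$. The Gauss sums at $\zeta'$ combine to $\gamma_M(\zeta')$, and the remaining factors combine to $\ev_\zeta C$.
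\end{proof}

\begin{remark}\label{r.FR}
The computation does not use the topological invariance of $\tau$, and it reproves that invariance for all $\zeta\in\cZ_\Lambda$ and all $\Lambda$-colors. Take $b=1$, and let $\hat L$ be a $+1$-framed unknot. By skewness it gives $\langle\hat L;L'\rangle/\langle U_+\rangle=\ev_\zeta\Psi(1,\rho)=\ev_\zeta\cT(x_T)$. By the claim in the proof of \cite[Proposition 2.13]{HL}, $\cT(x_T)$ is the invariant of the link obtained from $L'$ by blowing down $\hat L$. Framing $-1$ follows by taking mirror images and complex conjugates. This is invariance under the Fenn--Rourke moves. Reversing a surgery component dualizes its colors, which does not change the mean.
\end{remark}

\section{Arbitrary rational homology spheres}\label{sec.general}

In the presence of $2$-torsion a chain presentation need not exist. We get around this by adding lens spaces and then canceling them. Let $N_k$ be the result of surgery on the $k$-framed unknot. The next lemma is a variant of the diagonalization lemmas of \cite{Oh,Le3,BL}, and is proved in Appendix \ref{app.chain}.

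\begin{lemma}\label{l.chain}
For every rational homology sphere $M$ there are integers $k_1,\dots,k_m$ of the form $\pm2^j$, with $m=0$ if $|H_1(M)|$ is odd, such that $M\#N_{k_1}\#\cdots\#N_{k_m}$, with any link in it, has a chain presentation.
\end{lemma}

\subsection{Lens spaces with a colored core}
Fix a type $c$ occurring in $\cZ_\Lambda$, and an integer $k$ dividing a power of $b$. For $\theta\in X_{++}\cap(\rho+\Lambda)$, let $L'_\theta\subset N_k$ be the $0$-framed meridian of the surgery unknot, with linking number $+1$ and color $V(\theta)$. Let $J_\theta\in\cS_{b,c}$ be the unified invariant of $(N_k,L'_\theta)$, which exists by Proposition \ref{p.chain}.

\begin{lemma}\label{l.lens}
The elements $J_\theta$ generate the unit ideal in every quotient $R_f$ of $\cS_{b,c}$.
\end{lemma}

\begin{proof}
In Proposition \ref{p.chain} we may take $\Psi(a,\mu)=q^{-aQ(\theta)}A(\mu,\theta)/\delta$. So $J_\theta$ is a unit times an element $\Xi(\theta)$ satisfying
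$$\delta\,\Xi(\theta)=\sum_{w\in W}\sgn(w)\,\bq^{-(\rho,w\theta)/k}\Av_{\lambda\in\rho+\Lambda}e_\bom\big(\tfrac k2|\lambda|^2+(\lambda,\rho+w\theta)\big).$$
The right side is skew in $\theta$. Extend $\Xi$ to a skew function on $\rho+\Lambda$; then the formula persists, and all values of $\Xi$ lie in the ideal generated by the $J_\theta$. The formula also shows that $F(\beta)=\Xi(\rho+\beta)$ is quasi-polynomial on the lattice $\Lambda$. For $y\in\Lambda$ put $\Xi_y=F[0;y]$. By Lemma \ref{l.interp}, $\Xi_y$ lies in our ideal in every $R_f$, and
$$\delta\,\Xi_y=\sum_{w\in W}\sgn(w)\,\bq^{-(\rho,w\rho)/k}\Av_{\lambda\in\rho+\Lambda}e_\bom\big(\tfrac k2|\lambda|^2+(\lambda,\rho+w\rho)+(w^{-1}\lambda,y)\big).$$

The functions $\lambda\mapsto e_\bom((\lambda,y))$ on $\rho+\Lambda$, with $y\in\Lambda$, span an algebra over $\BZ[1/b,\bom]$. It contains $e_\bom(\pm\frac12|\lambda|^2)$, because $g_\pm(\bom)$ are units and
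$$g_\mp(\bom)\,e_\bom\big(\pm\tfrac12|\lambda|^2\big)=\Av_{y\in\Lambda}e_\bom\big(\mp\tfrac12|y|^2\mp(\lambda,y)\big).$$
Hence we can write $e_\bom(\frac{1-k}2|\lambda|^2)=\sum_yC_y\,e_\bom((\lambda,y))$, a finite sum with $C_y\in\BZ[1/b,\bom]$. Put $\Xi'=\sum_yC_y\Xi_y$. Since $|w^{-1}\lambda|=|\lambda|$, completing the square gives
\begin{align*}
\delta\,\Xi'&=\sum_{w\in W}\sgn(w)\,\bq^{-(\rho,w\rho)/k}\Av_{\lambda\in\rho+\Lambda}e_\bom\big(\tfrac12|\lambda|^2+(\lambda,\rho+w\rho)\big)\\
&=g_+(\bom)\,e_\bom(-|\rho|^2)\,\delta(\tilde u),\qquad\text{where }\tilde u=\bq^{-1/(2Dk)}\bom^{-1}.
\end{align*}

Let $\zeta$ be any root of unity of type $c$. Then $T_\zeta\tilde u=\tilde\zeta e^{-\ve/(2Dk)}$, where $\tilde\zeta$ has the same order as $\zeta$. Up to a unit, $\delta(\tilde u)/\delta(u)$ is a product of factors $(\tilde u^m-1)/(u^m-1)$. The value of such a factor at $\zeta$ is the cyclotomic unit $(\tilde\zeta^m-1)/(\zeta^m-1)$ if $\zeta^m\ne1$, and is $-1/k$ otherwise. So $\ev_\zeta\Xi'$ is a unit of $\BZ[1/b,\zeta]$. Every maximal ideal of $R_f$ contains a cyclotomic factor of $f$. Hence $\Xi'$ is a unit of $R_f$.
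\end{proof}

\begin{example}\label{e.lens}
For $c=1$ we can take $\Xi'=\Xi(\rho)$, so the unified invariant of $N_k$ with the empty link is a unit of $\cS_{b,1}$. For $k>0$, formula \eqref{eq.J} shows that it equals
$$\bq^{-(k-1)(k-2)|\rho|^2/2k}\prod_{\alpha>0}\frac{\bq^{(\alpha,\rho)/2k}-\bq^{-(\alpha,\rho)/2k}}{q^{(\alpha,\rho)/2}-q^{-(\alpha,\rho)/2}} .$$
Its value at $u=1$ is $k^{-t}$. Thus the denominators allowed in Theorem \ref{main} do occur.
\end{example}

\subsection{Cancellation}

\begin{lemma}\label{l.cancel}
Suppose that $(M\#N_k,\,L'\cup L'_\theta)$ has a unified invariant $J'_\theta$ of type $c$ for every $\theta$. Then $(M,L')$ has one.
\end{lemma}

\begin{proof}
Both $\tau$ and $\gamma$ are multiplicative under connected sum. So for $\zeta\in\cZ_\Lambda$ of type $c$,
\begin{equation}\label{eq.mult}
\ev_\zeta J'_\theta=\frac{\tau_{M,L'}(\zeta)}{\gamma_M(\zeta')}\,\ev_\zeta J_\theta .
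\end{equation}
By Lemma \ref{l.unique}, $J'_\theta J_{\theta'}=J'_{\theta'}J_\theta$ for all $\theta,\theta'$. In $R_f$ write $1=\sum r_\theta J_\theta$, and put $x_f=\sum r_\theta J'_\theta$. Then $x_fJ_\theta=J'_\theta$ in $R_f$ for all $\theta$, and by Lemma \ref{l.lens} these equations determine $x_f$. Hence the $x_f$ define an element $x\in\cS_{b,c}$ with $xJ_\theta=J'_\theta$. For each $\zeta$, Lemma \ref{l.lens} provides a $\theta$ with $\ev_\zeta J_\theta\ne0$. Now \eqref{eq.mult} shows that $x$ satisfies \eqref{eq.main}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec.proof}
It suffices to treat each type $c$ separately. Uniqueness is Lemma \ref{l.unique}. Take $k_1,\dots,k_m$ as in Lemma \ref{l.chain}; they divide a power of $b$. By Proposition \ref{p.chain}, every $\Lambda$-colored link in $M\#N_{k_1}\#\cdots\#N_{k_m}$ has a unified invariant of type $c$. Applying Lemma \ref{l.cancel} $m$ times gives the same conclusion for $M$.\qed

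\subsection{Proofs of the consequences}\label{sec.cons}
Corollary \ref{c.det} follows at once from Theorem \ref{main}, Lemma \ref{l.unique}, (R1) and (R2).

\begin{proof}[Proof of Proposition \ref{p.q}]
Let $\Lambda=Y$. Invariants of $Y$-colored links lie in $\BZ[q^{\pm1}]$ \cite{Le1}. So both the condition $\zeta\in\cZ_Y$ and the number $\tau_{M,L'}(\zeta)\in\BQ(\xi)$ depend only on $\xi$. As $Y$ is even, $\gamma_M(\zeta')$ is a function of $\xi$ times $e_{\zeta'}(m|\rho|^2/2)$, where $m=\chi^{\mathsf T}B\chi-\sigma_++\sigma_-$. Note that $|\rho|^2\in\frac12\BZ$.

If $b$ is even, then $\zeta'$ has odd order, and $e_{\zeta'}(m|\rho|^2/2)$ is determined by its fourth power, hence by $\xi$. Put $j=0$ in this case. If $b$ is odd, then $B$ is nonsingular modulo $2$, so $\chi^{\mathsf T}B\chi\equiv|I|\pmod2$ and $m$ is even. Put $j=m|\rho|^2\in\BZ$. Then $e_{\zeta'}(j/2)=\zeta^{Dj}\omega^{-Dj}$, and $\omega^D$ is determined by $\xi$ because $\omega$ has odd order. In both cases $\ev_\zeta(v^jJ^Y_{M,L'})$ depends only on $\xi$.

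The condition $g_+(\omega)\ne0$ also depends only on $\xi$. So polynomials in $q$ are cofinal in the system defining $\cS^Y_b$, and $\cS^Y_b=\bigoplus_{i=0}^{2D-1}u^i\cS'$, where $\cS'$ is the closure of $\BZ[1/b][q]$. Write $v^jJ^Y_{M,L'}=\sum u^iJ_i$ with $J_i\in\cS'$. Letting $\zeta$ run over the $2D$-th roots of a fixed $\xi$, we see that $J_i$ vanishes on $\cZ_Y$ for $i\ne0$. By Lemma \ref{l.unique}, $J_i=0$ for $i\neq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.int}]
By Theorem \ref{main} and Lemma \ref{l.Gauss}(b), $\tau_{M,L'}(\zeta)\in\BZ[1/b,\zeta]$. For any surgery link, \eqref{eq.unfold} gives
$$\Big(\frac{\delta(\zeta)}{|W|}\Big)^{|I|}\langle\hat L;L'\rangle=\Av_\lambda e_\zeta\Big(\sum_j(\lambda_j,\rho)\Big)\,\ev_\zeta J_{\hat L\cup L'}(\lambda).$$
This is the mean of an $s\Lambda^I$-periodic function with values in $\BZ[\zeta]$. By \eqref{eq.tau} and Lemma \ref{l.Gauss}(a), $\tau_{M,L'}(\zeta)\in\BZ[1/s,\zeta]$. Intersecting the two rings proves the first statement. For $\Lambda=Y$ the invariant lies in $\BQ(\xi)$ and depends only on $\xi$, so we may choose $\zeta$ such that $s$ and $r$ have the same prime factors.
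\end{proof}

\begin{proof}[Proof of Proposition \ref{p.Oh}]
We first show that $J^X_M$ and $J^Y_M$ have the same component in $\cS_{b,1}$. A function $\Psi$ for $\Lambda=Y$ also serves for $\Lambda=X$, and for $c=1$ the expression \eqref{eq.J} does not involve $\Lambda$. This settles the case of a chain presentation. The general case follows from Lemma \ref{l.chain}, multiplicativity and Example \ref{e.lens}.

The Ohtsuki series $\sum a_k(q-1)^k$ is characterized as follows \cite[Section 5]{Le2}. For each $n$, all large primes $r$, and $\xi$ of order $r$,
$$\Big(\frac br\Big)^\ell\tau^{P\fg}_M(\xi)\equiv\sum_{k<n}a_k(\xi-1)^k\quad\text{modulo }(\xi-1)^n\,\BZ_{(r)}[\xi].$$
Choose $\zeta$ of order $r$. By Lemma \ref{l.Gauss}(c) the left side is $\ev_\zeta J^Y_M$. Representing $J^Y_M$ by a polynomial modulo $(u^r-1)^n$, we see that this value is congruent modulo $(\zeta-1)^n$ to the value at $\zeta$ of the truncated Taylor series at $u=1$. The change of variable from $u-1$ to $q-1$ is invertible over $\BZ[1/2D]$. So the Taylor series satisfies the characterizing congruences. The last assertion follows from Proposition \ref{p.q}.
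\end{proof}

\begin{proof}[Proof of Corollary \ref{c.LMO}]
By \cite{KLO}, the LMO invariant and $b$ determine $\tau^\fg_\infty(M)$ for every $\fg$. By Proposition \ref{p.Oh} and (R1), they determine the component of $J^\Lambda_M$ in $\cS_{b,1}$. Now apply \eqref{eq.main}, and Lemma \ref{l.Gauss}(c) for the last statement.
\end{proof}

\appendix

\section{Proof of Lemma \ref{l.Gauss}}\label{app.Gauss}

We use the following classical fact \cite[Appendix 4]{MH}, \cite{De}. Let $\theta$ be a quadratic function from a finite abelian group to the roots of unity, and let $R$ be the radical of its bicharacter. Then $\theta|_R$ is a character. The mean of $\theta$ is zero unless this character is trivial. If it is trivial, the mean is a root of unity divided by the square root of the index of $R$.

(a) Up to a root of unity, $g_+(\eta)$ is the mean of $\theta(\beta)=e_\eta(\frac12|\beta|^2+(\beta,\rho))$ on $\Lambda/s\Lambda$. Its radical is $R=\{\beta\mid e_\eta((\beta,\Lambda))=1\}$. On $R$ we have $\theta(\beta)^2=e_\eta((\beta,\beta+2\rho))=1$, so $\theta|_R=1$ when $s$ is odd. The number $g_-(\eta)$ is the complex conjugate of $g_+(\eta)$. If they are nonzero, then $(g_+g_-)^{-1}$ is the index of $R$, which divides $s^\ell$.

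(b) Two characteristic vectors differ by an element of $2B^{-1}\BZ^I$. This changes $\chi\rho$ by an element congruent modulo $sX^I$ to one in $\Lambda^I$. So $g_B$ does not depend on $\chi$. It is unchanged by integral congruence of $B$ and multiplicative under block sum, and $g_{(\pm1)}=g_\pm$. Hence $\gamma_M$ is invariant under Kirby moves and multiplicative. An integral homology sphere has a diagonal linking matrix with entries $\pm1$, so that $\gamma_M=1$.

Up to a root of unity, $g_B(\eta)$ is the mean of $e_\eta\big(\frac12B(\beta)+\sum_j(B\chi)_j(\beta_j,\rho)\big)$ on $(\Lambda/s\Lambda)^I$. Since $B$ is invertible modulo $s$, the radical is $R^I$. On it the function equals $\prod_j\theta(\beta_j)^{B_{jj}}=1$. By the fact above, $\gamma_M(\eta)$ is a root of unity.

(c) For odd $s$ we have $\rho\equiv(s+1)\rho\in\Lambda$ modulo $sX$. So $\chi\rho$ may be dropped, and $g_B$ depends only on the congruence class of $B$ over $\BZ/s$. This class is determined by the size and the determinant. After stabilizing we may assume $\sigma_+>0$, and replace $B$ by $\operatorname{diag}(|\det B|,1,\dots,1,-1,\dots,-1)$ with $\sigma_-$ entries $-1$. Then $\gamma_M=g_{(|\det B|)}/g_+$. If $s$ is a prime not dividing $6D$, the form $D|\beta|^2$ is nondegenerate on $\Lambda/s\Lambda$. Diagonalizing it writes both sums as products of $\ell$ classical Gauss sums, which gives the Legendre symbol.\qed

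\section{Proof of Lemma \ref{l.chain}}\label{app.chain}

\subsection{Linking forms}
By \cite{Wa}, the linking form of $M$ is an orthogonal sum of forms on cyclic groups and forms on groups $(\BZ/2^j)^2$. The latter have generators $x,y$ with $x\cdot y=2^{-j}$ and $x\cdot x,\ y\cdot y\in2^{1-j}\BZ/\BZ$. For each such summand add one of the lens spaces $N_{\pm2^j}$, chosen to have a generator $z$ with $z\cdot z=2^{-j}$. The elements $x+z$ and $y-z$ are orthogonal, and their self-linking numbers are odd multiples of $2^{-j}$. So they generate orthogonal cyclic summands, whose complement in $\langle x,y,z\rangle$ is cyclic. We may therefore assume that $H_1(M)$ is an orthogonal sum of cyclic groups, of orders $b_1,\dots,b_n$.

\subsection{Surgery presentation}
Represent their generators by disjoint knots. The mutual linking numbers are integers, and we make them zero by band sums with meridians. Let $E$ be the exterior of this link, with meridians $m_i$ and longitudes $l_i$. The $m_i$ form a basis of $H_1(E;\BQ)$, in which $l_i=(b'_i/b_i)m_i$. Here $b'_i$ is prime to $b_i$, because the linking form is nondegenerate.

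The $m_i$ and $l_i$ generate $H_1(E;\BZ)$, so this group maps onto $\bigoplus_i\frac1{b_i}\BZ m_i$. The subgroup $\bigoplus_i\BZ m_i$ has index $b_1\cdots b_n$ on both sides, so the map is an isomorphism. Fill the $i$-th boundary torus along a simple curve of class $m_i/b_i$. The result is an integral homology sphere $\Sigma$. The cores of the fillings have zero mutual linking numbers in $\Sigma$, since the homology of the $i$-th torus maps into $\frac1{b_i}\BZ m_i$.

Present $\Sigma$ by surgery on an algebraically split $\pm1$-framed link $L_0\subset S^3$. Slide the cores over $L_0$ until their linking numbers with $L_0$ vanish. Their mutual linking numbers in $S^3$ then agree with those in $\Sigma$. Thus $M$ is obtained by rational surgery on an algebraically split link in $S^3$. Any link in $M$ can be moved off the surgery solid tori. Expanding each surgery coefficient as a continued fraction now gives a chain presentation.\qed

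\section{Table of notations}

\begin{center}
\begin{tabular}{|l|l|l|}
\hline
Notation & Section & Meaning\\
\hline
$\zeta=\zeta'\omega$, $c$ & \ref{sec.rings} & factorization and type of a root of unity\\
$R_f$, $\cS_{b,c}$, $\cS^\Lambda_b$, $T_\zeta$ & \ref{sec.rings} & cyclotomic completions, Taylor expansion\\
$Q$, $A$, $\delta$, $V(\mu)$, $\tr_\mu$ & \ref{sec.forms} & twist exponent, Weyl sums, colors\\
$\VL$, $\cU_\Lambda$, $\XL$, $\tK_n$ & \ref{sec.forms} & integral forms and their completion\\
$\cT$, $\sP$ & \ref{sec.forms} & twist form, twist operator\\
$e_\eta$, $\vartheta_\nu$, $\Psi$ & \ref{sec.twists} & characters, invariant of iterated twists\\
$F[x;y]$, $\bq^x$, $\bom$ & \ref{sec.interp} & values at fractional arguments\\
$g_\pm$, $g_B$, $\gamma_M$, $\cZ_\Lambda$ & \ref{sec.WRT} & Gauss sums, domain of the WRT invariant\\
\hline
\end{tabular}
\end{center}

\begin{thebibliography}{BBuL}

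\bibitem[BBlL]{BBlL} A. Beliakova, C. Blanchet and T. T. Q. L\^e, \emph{Unified quantum invariants and their refinements for homology $3$-spheres with $2$-torsion}, Fund. Math. \textbf{201} (2008), 217--239.

\bibitem[BBuL]{BBuL} A. Beliakova, I. B\"uhler and T. T. Q. L\^e, \emph{A unified quantum $SO(3)$ invariant for rational homology $3$-spheres}, Invent. Math. \textbf{185} (2011), 121--174.

\bibitem[BCL]{BCL} A. Beliakova, Q. Chen and T. T. Q. L\^e, \emph{On the integrality of the Witten--Reshetikhin--Turaev $3$-manifold invariants}, Quantum Topol. \textbf{5} (2014), 99--141.

\bibitem[BG]{BG} A. Beliakova and E. Gorsky, \emph{Cyclotomic expansions for $\mathfrak{gl}_N$ knot invariants via interpolation Macdonald polynomials}, arXiv:2101.08243.

\bibitem[BL]{BL} A. Beliakova and T. T. Q. L\^e, \emph{Integrality of quantum $3$-manifold invariants and a rational surgery formula}, Compos. Math. \textbf{143} (2007), 1593--1612.

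\bibitem[Bu]{Bu} I. B\"uhler, \emph{Unified quantum $SO(3)$ and $SU(2)$ invariants for rational homology $3$-spheres}, arXiv:1011.5652.

\bibitem[De]{De} F. Deloup, \emph{Linking forms, reciprocity for Gauss sums and invariants of $3$-manifolds}, Trans. Amer. Math. Soc. \textbf{351} (1999).

\bibitem[EK]{EK} P. Etingof and A. Kirillov Jr., \emph{Macdonald's polynomials and representations of quantum groups}, Math. Res. Lett. \textbf{1} (1994), 279--296.

\bibitem[Gi]{Gi} P. M. Gilmer, \emph{Congruence and quantum invariants of $3$-manifolds}, Algebr. Geom. Topol. \textbf{7} (2007), 1767--1790.

\bibitem[Ha1]{Ha1} K. Habiro, \emph{Cyclotomic completions of polynomial rings}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 1127--1146.

\bibitem[Ha2]{Ha2} K. Habiro, \emph{Bottom tangles and universal invariants}, Algebr. Geom. Topol. \textbf{6} (2006), 1113--1214.

\bibitem[Ha3]{Ha3} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. \textbf{171} (2008), 1--81.

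\bibitem[HL]{HL} K. Habiro and T. T. Q. L\^e, \emph{Unified quantum invariants for integral homology spheres associated with simple Lie algebras}, Geom. Topol. \textbf{20} (2016), 2687--2835; arXiv:1503.03549.

\bibitem[KLO]{KLO} T. Kuriya, T. T. Q. L\^e and T. Ohtsuki, \emph{The perturbative invariants of rational homology $3$-spheres can be recovered from the LMO invariant}, J. Topol. \textbf{5} (2012), 458--484.

\bibitem[La]{La} M. Lackenby, \emph{Fox's congruence classes and the quantum-$SU(2)$ invariants of links in $3$-manifolds}, Comment. Math. Helv. \textbf{71} (1996), 664--677.

\bibitem[Le1]{Le1} T. T. Q. L\^e, \emph{Integrality and symmetry of quantum link invariants}, Duke Math. J. \textbf{102} (2000), 273--306.

\bibitem[Le2]{Le2} T. T. Q. L\^e, \emph{Quantum invariants of $3$-manifolds: integrality, splitting, and perturbative expansion}, Topology Appl. \textbf{127} (2003), 125--152.

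\bibitem[Le3]{Le3} T. T. Q. L\^e, \emph{Strong integrality of quantum invariants of $3$-manifolds}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2941--2963.

\bibitem[LMO]{LMO} T. T. Q. L\^e, J. Murakami and T. Ohtsuki, \emph{On a universal perturbative invariant of $3$-manifolds}, Topology \textbf{37} (1998), 539--574.

\bibitem[MH]{MH} J. Milnor and D. Husemoller, \emph{Symmetric bilinear forms}, Springer, 1973.

\bibitem[Oh]{Oh} T. Ohtsuki, \emph{A polynomial invariant of rational homology $3$-spheres}, Invent. Math. \textbf{123} (1996), 241--257.

\bibitem[RT]{RT} N. Reshetikhin and V. Turaev, \emph{Invariants of $3$-manifolds via link polynomials and quantum groups}, Invent. Math. \textbf{103} (1991), 547--597.

\bibitem[Ro]{Ro} L. Rozansky, \emph{On $p$-adic properties of the Witten--Reshetikhin--Turaev invariant}, in: Primes and knots, Contemp. Math. \textbf{416} (2006), 213--236.

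\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Quadratic forms on finite groups, and related topics}, Topology \textbf{2} (1963), 281--298.

\bibitem[Wi]{Wi} E. Witten, \emph{Quantum field theory and the Jones polynomial}, Comm. Math. Phys. \textbf{121} (1989), 351--399.

\end{thebibliography}
\end{document}
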